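\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbf E}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ha}{\hat\alpha}

\title[The Coulomb phase of the six-vertex model]{On the Coulomb phase of the six-vertex model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the six-vertex model with parameter $c\in[1,2]$ on the NbO lattice, a three-dimensional $4$-regular lattice with cubic symmetry, in any state obtained by sending the weight of defects to zero. We show that the rescaled arrows converge to a multiple of the divergence-free Gaussian white noise, and that this multiple is nonzero for $c\in[1,6/5]$. In particular, ice ($c=1$) on this lattice is in a Coulomb phase, with dipolar correlations and a pinch point in its structure factor.

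The proof uses the fact that the model is a reversible Markov chain in six different directions. The other ingredients are the Lee--Yang theorem and an infrared bound for a loop representation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and main results}
The six-vertex model describes random orientations of a $4$-regular graph that obey the \emph{ice rule}: each vertex has two incoming and two outgoing arrows. Pauling~\cite{Pau} proposed it for a three-dimensional crystal, but its rigorous theory is mostly planar. On the square lattice the arrows encode a height function. Lis~\cite{Lis} proved that this function delocalizes when the weight $c$ lies in $[\sqrt{2+\sqrt2},2]$, and Duminil-Copin, Karrila, Manolescu and Oulamara~\cite{DKMO} did so for $c\in[1,2]$. Convergence to the Gaussian free field has since been obtained for $c\in[\sqrt3,2]$ in~\cite{DKLM} (see also~\cite{ADHLM}) and for all $c\in(0,2]$ in~\cite{OAI}. These works rely on planarity or exact solvability.

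In three dimensions there is no height function, and the analogue of the delocalized regime is the \emph{Coulomb phase}. It is predicted~\cite{YA,IGMS,Hen} that at large scales the arrows behave like a white noise conditioned to be divergence free. Their correlations should then be dipolar, and their structure factor should have a discontinuity, called a \emph{pinch point}, of the kind seen in neutron scattering on spin ice. To our knowledge this has not been proved for the ice model on any three-dimensional lattice. The closest rigorous results concern massless phases of abelian spin and gauge models at weak coupling~\cite{FS}, and dimers, for which long-range order of monomers and macroscopic loops~\cite{SS,Tag,QT} and large deviations~\cite{CSW} have been studied.

In this article we prove the prediction on the \emph{NbO lattice} $\LL$, known in the study of loop models as the three-dimensional L-lattice~\cite{NCSOS}. Its vertex set is
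\[
V=\{x\in\Z^3:\ x_1,x_2,x_3\text{ do not all have the same parity}\},
\]
and edges join vertices at distance one. As on $\Z^2$, every vertex is the crossing of two perpendicular lines. We give a vertex weight $c$ if the arrows alternate between in and out around it, and weight $1$ in the other four cases allowed by the ice rule. For $c=1$ this is the ice model.

We construct infinite-volume measures by first allowing defects, which are also present in real ice. Call half-edges \emph{legs}, and put an arrow on every leg, subject to the ice rule and the above vertex weights. An edge whose two arrows disagree is a \emph{defect} and has weight $\eps\in(0,1)$. Let $\Gamma$ be the group of translations generated by the vectors $2(e_i\pm e_j)$, $i\ne j$. A \emph{torus} $\T$ is the quotient of $\LL$ by a finite-index subgroup of $\Gamma$, and $\mu_{\T,\eps}$ is the resulting probability measure on $\T$.

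Write $\sigma_a=1$ if the arrow on the leg $a$ points away from its vertex and $\sigma_a=-1$ otherwise, and let $e_a$ be the outward unit vector along $a$. The \emph{polarization} is
\[
B(v)=\tfrac12\sum_{a\text{ at }v}\sigma_ae_a,\qquad B(f)=\sum_{v\in V}f(v)\cdot B(v).
\]

\begin{theorem}\label{thm:existence}
Let $c\in[1,2]$.
\begin{itemize}
\item[$(i)$] As the shortest period of $\T$ tends to infinity, $\mu_{\T,\eps}$ converges weakly to a measure $\mu_\eps$.
\item[$(ii)$] Every weak limit point $\mu$ of $\mu_\eps$ as $\eps\to0$ is a Gibbs measure of the six-vertex model without defects. It is invariant under the symmetries of $\LL$ and under arrow reversal, and it is mixing.
\item[$(iii)$] For $q\in[2,\infty)$ we have $\|B(f)\|_{L^q(\mu)}\le C_q\|f\|_{\ell^2(V)}$.
\end{itemize}
\end{theorem}

Let $U$ be uniform in a fundamental domain of $\Gamma$ and independent of the arrows. By $(iii)$, the quadratic form on the left of \eqref{eq:S} is bounded on $L^2(\R^3;\mathbb C^3)$, and it is translation invariant. Hence
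\begin{equation}\label{eq:S}
\E\,|B(f(\cdot+U))|^2=(2\pi)^{-3}\int S_k[\hat f(k)]\,dk
\end{equation}
for a bounded family of nonnegative Hermitian forms $S_k$ on $\mathbb C^3$, called the \emph{structure factor}. Here $S[z]=S(z,z)$ and $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$. Let $\Pi_k=I-kk^T/|k|^2$. This is the symbol of the orthogonal projection $\Pi$ onto divergence-free vector fields. Finally let $B_L(f)=L^{-3/2}B(f(\cdot/L))$.

\begin{theorem}[Coulomb phase]\label{thm:main}
Let $c\in[1,2]$ and let $\mu$ be as in Theorem~\ref{thm:existence}. There exists $\kappa\in[0,\infty)$ with the following properties.
\begin{itemize}
\item[$(i)$] $\operatorname{ess\,sup}_{|k|\le\delta}\|S_k-\kappa\Pi_k\|\to0$ as $\delta\to0$.
\item[$(ii)$] As $L\to\infty$, the field $B_L$ converges to the centered Gaussian field with covariance $\kappa\langle f,\Pi f'\rangle$. The convergence holds in law in $H^{-s}_{\mathrm{loc}}$ for $s>3/2$, and for all moments of $B_L(f)$ with $f$ a real Schwartz function.
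\item[$(iii)$] If $c\in[1,6/5]$, then $\kappa>0$.
\end{itemize}
\end{theorem}

Off the diagonal, the limiting covariance has the dipolar kernel
\[
\kappa\,\frac{3x_ix_j-\delta_{ij}|x|^2}{4\pi|x|^5}.
\]

Some questions are left open. We do not prove that the limit point $\mu$ is unique, nor that it is the limit of the torus measures with $\eps=0$. The bound $6/5$ comes from our estimates and should not be sharp. Our method does not cover the diamond lattice or hexagonal ice, whose mirror planes are either too few or contain edges.

\subsection*{Outline of the approach}
The lattice $\LL$ has six families of mirror planes that contain no edges. Read across any one family, the model is a reversible Markov chain, and time reversal is reflection combined with arrow reversal. The components of $B$ tangent to the mirrors change sign under time reversal. A sum of such odd observables is the sum of a forward and a backward martingale, as in the work of Lyons and Zheng~\cite{LZ}. Applying this in three directions in turn gives Theorem~\ref{thm:existence}$(iii)$.

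Reversibility also gives a spectral representation of $S_k$ along every line perpendicular to a mirror. With the ice rule, it makes one component of $S_k$ monotone and another one convex along the line. We show that $\kappa\Pi_k$ is the only limit compatible with all six directions. Spectral representations are also central in the planar proof~\cite{DKLM}, and reflection positivity in non-orthogonal planes was recently used to prove rotational invariance for spin models~\cite{Qiu,Rot}.

To prove Gaussianity we approximate $B_L(f)$ by a martingale, in the spirit of Kipnis and Varadhan~\cite{KV}. The difficulty is to show that its quadratic variation is deterministic, since we have no mixing at the scale $L$. We show that fourth moments hardly change when the signs of parallel layers are flipped. Random flips in four directions then reduce the problem to a law of large numbers for local observables.

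Finally, we prove an infrared bound in the sense of Fr\"ohlich, Simon and Spencer~\cite{FSS}. Our tori are reflection positive only for some of the mirrors, so we combine the six directions in infinite volume. The bound shows that a positive fraction of the edges in a loop representation stays connected to defects as $\eps\to0$. An uncertainty inequality, similar to that of Pitaevskii and Stringari~\cite{PS}, turns this into $\kappa>0$.

Throughout, $c\in[1,2]$ and $\|\cdot\|_q$ is the $L^q$ norm. An \emph{observable} is a function of finitely many $\sigma_a$, and it is \emph{supported} in a region if these legs lie in it. We write $\tau_xX$ for its translate by $x\in\Gamma$.

\section{The loop representation and the mirrors}

\subsection{Loops and colours}
A \emph{loop configuration} on $\T$ consists of a pairing of the four legs at every vertex, and of a set of \emph{cut} edges. It splits the legs into components, which are closed loops and \emph{open strands} ending at cuts. Its weight is the product of the following factors:
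\begin{itemize}
\item $c/2$ for each of the two pairings of perpendicular legs, and $1-c/2$ for the pairing of opposite legs;
\item $\eps$ for each cut edge and $1-\eps$ for each other edge;
\item $2$ for each component.
\end{itemize}
Orienting the components uniformly and independently gives $\mu_{\T,\eps}$. Indeed, an alternating vertex is compatible with the first two pairings, any other vertex with one of them and the third, and a defect requires a cut. Cutting an edge adds at most one component, so
\begin{equation}\label{eq:cut}
\mathbf P(\text{a given edge is cut})\le 2\eps/(1-\eps).
\end{equation}

If we instead colour the components by independent signs, we get the \emph{colour model} $\nu_{\T,\eps}$; compare~\cite{Nag,Uel}. We denote the colour of a leg by $\sigma_a$ as well. An edge has weight $1$ or $\eps$ according to whether its two colours agree or not. A vertex has weight $1+c/2$ if its four colours agree, the weight of the corresponding pairing if each colour appears twice, and weight $0$ otherwise.

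\subsection{A reversible Markov chain}
The \emph{roots} are the twelve vectors $\pm e_i\pm e_j$, $i\neq j$. For a root $\alpha$ put $\ha=\alpha/\sqrt2$, and abbreviate the translation by $2\alpha$ to $\tau_\alpha$. The $\alpha$-\emph{mirrors} are the planes $\{\alpha\cdot x=2j\}$, $j\in\Z$, and ``right'' refers to the direction of $\alpha$. The reflection in a mirror $H$ preserves $\LL$. No edge lies in $H$ or crosses it, and each vertex of $H$ has two perpendicular legs on either side. Two perpendicular edges with a common vertex are separated by exactly one mirror, which exchanges them.

Let $\theta=\theta_H$ reflect a configuration in $H$ and, in the arrow model, also reverse all arrows. An observable is \emph{odd} about $H$ if $\theta X=-X$. The weight of a vertex of $H$ is a matrix entry $K(\theta\sigma,\sigma)$, where both arguments are restricted to the two right legs. In the basis $++,--,+-,-+$,
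\begin{equation}\label{eq:K}
K=\begin{pmatrix}1&0\\0&1\end{pmatrix}\oplus\begin{pmatrix}c&1\\1&c\end{pmatrix}
\quad\text{or}\quad
K=\frac12\begin{pmatrix}2+c&c\\c&2+c\end{pmatrix}\oplus\frac12\begin{pmatrix}c&2-c\\2-c&c\end{pmatrix},
\end{equation}
for arrows and colours respectively. Since $c\geq1$, each block is a nonnegative combination of the identity and the all-ones matrix. Thus $K=\sum_i k_ik_i^T$ with nonzero nonnegative vectors $k_i$. We regard $i$ as an additional random \emph{label} of the vertex, which is fixed by $\theta$.

Fix $\alpha$, and consider either model on a cylinder $\LL/n(\Gamma\cap\alpha^\perp)$, defined as the limit of long tori. The label configurations on successive $\alpha$-mirrors interact alternately through a matrix $M$ with positive entries and its transpose. By the Perron--Frobenius theorem, the labels on every second mirror form a stationary reversible Markov chain. Its transition operator $T$ is similar to a multiple of $MM^T$, so $0\le T\le1$ in $L^2$. Given the labels on a mirror, the two sides are independent.

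A \emph{block} of size $m$ is the region between an $\alpha$-mirror $H$ and $\tau_\alpha^mH$. Its middle plane is a mirror.

\begin{lemma}\label{lem:chain}
The following holds on the cylinder.
\begin{itemize}
\item[$(a)$] Let $X$ be supported to the right of $H$. There is a finite measure $\rho$ on $[0,1]$ with $\E[\overline{\theta X}\,\tau_\alpha^nX]=\int\lambda^n\,d\rho$ for $n\ge0$. If $F$ is supported to the left of $H$ and $Q$ is a polynomial, then
\[
|\E[FX]|^2\le\|F\|_2^2\,\E[\overline{\theta X}X],\qquad |\E[F\,Q(\tau_\alpha)X]|\le\|F\|_2\|X\|_2\max_{[0,1]}|Q|.
\]
\item[$(b)$] Let $X_1,\dots,X_N$ be real and supported in consecutive blocks of size $m$, each odd about the middle of its block. Then $\|\sum X_n\|_q^2\le C_q\sum\|X_n\|_q^2$ for $q\in[2,\infty)$, where $C_q$ depends only on $q$.
\item[$(c)$] Suppose moreover that $X_{n+1}=\tau_\alpha^mX_n$ and $N\ge2$, and let $\Delta=N\|X_1\|_2^2-\|\sum X_n\|_2^2$. If $|W|\le1$ is supported to the left of the first block, then
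\[
\Big|\E\Big[W\Big(\big(\textstyle\sum X_n\big)^2-\sum X_n^2\Big)\Big]\Big|\le5\sqrt{N\Delta}\,\|X_1\|_2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $\varphi$ is the conditional expectation of $X$ given the labels on $H$, then that of $\tau_\alpha^nX$ is $T^n\varphi$. This gives $(a)$.

For $(b)$ and $(c)$, let $\xi_n,\xi_{n+1}$ be the labels on the two sides of block $n$, and write $T$ for $T^m$. By oddness, if $\E[X_n|\xi_n]=\varphi_n(\xi_n)$, then $\E[X_n|\xi_{n+1}]=-\varphi_n(\xi_{n+1})$. The operator $1-T$ has norm at most $1$ on $L^2$ and at most $2$ on $L^\infty$, hence at most $2^{1-2/q}$ on $L^q$. So
\[
\psi_n=(1+T)^{-1}\varphi_n=\sum_{j\ge0}2^{-j-1}(1-T)^j\varphi_n
\]
satisfies $\|\psi_n\|_q\le C_q\|X_n\|_q$. The variables $X_n-\psi_n(\xi_n)-\psi_n(\xi_{n+1})$ are forward martingale differences, and $X_n+\psi_n(\xi_n)+\psi_n(\xi_{n+1})$ are backward ones. Their average is $X_n$, so $(b)$ follows from Burkholder's inequality.

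In $(c)$ all $\varphi_n$ equal one function $\varphi$, and $\Delta=2\sum_{j=1}^{N-1}(N-j)\langle\varphi,T^{j-1}\varphi\rangle$. As $0\le T^j\le T^{j-1}$, we get $N\|\varphi\|_2^2\le\Delta$ and $\|\sum\varphi(\xi_n)\|_2^2\le2\Delta$. The expectation in $(c)$ vanishes if $X_n$ is replaced by the martingale difference $X_n-\varphi(\xi_n)$. By Cauchy--Schwarz this replacement costs at most $(2\sqrt2+2)\sqrt{N\Delta}\|X_1\|_2$.
\end{proof}

\section{The infinite volume limit}
In this section we prove Theorem~\ref{thm:existence}.

\subsection{Convergence of $\mu_{\T,\eps}$}
We use the Lee--Yang method of~\cite{Asa,SF,PL}.

\begin{proposition}\label{prop:LY}
For fixed $\eps$, the measures $\mu_{\T,\eps}$ and $\nu_{\T,\eps}$ converge to limits $\mu_\eps$ and $\nu_\eps$. Covariances of observables decay exponentially in the distance, uniformly in $\T$.
\end{proposition}

\begin{proof}
For a vertex with weight function $w$, let $P(z)=\sum_\sigma w(\sigma)\prod_{a=1}^4(1+z_a\sigma_a)$. In the arrow model, with the legs in cyclic order and $u_a=(1+z_a)/(1-z_a)$,
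\[
P(z)=\big[(u_1+u_3)(u_2+u_4)+c(u_1u_3+u_2u_4)\big]\prod_a(1-z_a).
\]
The Hessian of the bracket has eigenvalues $c+2,c-2,-c,-c$. A quadratic form with nonnegative coefficients and exactly one positive eigenvalue does not vanish when all its variables have positive real part~\cite[Theorem 5.3]{COSW}. So $P$ has no zero in the open unit polydisc. Expanding in pairings shows that the polynomial of the colour model is $P(iz)$, so it has none either.

If $A_0+A_1z+A_2z'+A_3zz'$ has no zero in the open unit bidisc, then $|A_j|\le|A_0|$ for all $j$, as one sees by taking $z'=0$, $z=0$ or $z=z'$. Hence $A_0+\sum b_jA_j\ne0$ when $\sum|b_j|<1$. Apply this to the product of the vertex polynomials, one edge at a time. We find that the partition function $Z$ is nonzero whenever each edge has a weight $1+b_1\sigma_a+b_2\sigma_{a'}+b_3\sigma_a\sigma_{a'}$ with $\sum|b_j|<1$.

Our edge weights are proportional to $1\mp y\sigma_a\sigma_{a'}$ with $y=(1-\eps)/(1+\eps)$. Let $y$ range over the unit disc. In the coefficients $b_j$ of $n$ given edges, $Z$ is a polynomial of degree at most $n$. It has no zero in the polydisc of radius $(1-|y|)/4$ around their actual values, so there it is at most $2^n$ times its modulus at the center. By Cauchy's estimates, the expectation of any observable is analytic in $y$ and locally bounded, uniformly in $\T$.

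At $y=0$ the vertices are independent. The Taylor coefficients at $0$ are therefore sums of cumulants over connected sets of edges. Each of them is independent of $\T$ once $\T$ is large, and a covariance vanishes to an order at least the distance between the supports. Vitali's theorem and the Schwarz lemma finish the proof.
\end{proof}

As the limits do not depend on the tori, they have all the symmetries of $\LL$. They are also the limits of the cylinder measures for every $\alpha$. The statements of Lemma~\ref{lem:chain} are preserved by weak limits. They therefore hold, for all roots at once, under $\mu_\eps$, $\nu_\eps$ and their limit points as $\eps\to0$. The rest of this section applies to all these measures, with constants independent of $\eps$.

\subsection{Moments of odd observables}
Let $\OO$ be the linear span of the observables that are odd about some mirror. The legs at a vertex $v$ span a plane containing two orthogonal roots $\alpha,\alpha'$, and $v$ lies on a mirror of each. The observable $\alpha'\cdot B(v)$ is odd about the $\alpha$-mirror, and vice versa. So the components of $B(v)$ belong to $\OO$. Moreover $\tau_\alpha=\theta'\theta$ for two adjacent mirrors, so for any observable $X$,
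\begin{equation}\label{eq:grad}
(1-\tau_\alpha)X=(X-\theta X)+(\theta X-\theta'\theta X)
\end{equation}
is a sum of two observables that are odd about $\alpha$-mirrors. For finitely supported $g:\Gamma\to\R$, write $X(g)=\sum_xg(x)\tau_xX$.

\begin{proposition}\label{prop:moments}
For $X\in\OO$ and $q\in[2,\infty)$, we have $\|X(g)\|_q\le C_{X,q}\|g\|_{\ell^2}$.
\end{proposition}

\begin{proof}
We may assume that $X$ is real and odd about an $\alpha$-mirror. Split $g$ according to $\alpha\cdot x$ modulo $4m$, with $m$ large enough in terms of the support of $X$. Lemma~\ref{lem:chain}$(b)$ gives
\begin{equation}\label{eq:slice}
\|X(g)\|_q^2\le C\sum_j\|X(g\one_{\alpha\cdot x=j})\|_q^2 .
\end{equation}
So we may assume that $g$ is supported in one plane $\{\alpha\cdot x=j\}$.

Then $Y=X(g)$ is odd and has bounded width. For $A_n=(2n+1)^{-1}\sum_{|i|\le n}\tau_\alpha^i$, the same lemma gives $\|A_nY\|_q\le Cn^{-1/2}\|Y\|_q\le\frac12\|Y\|_q$ with a fixed large $n$. The Laurent polynomial $1-A_n$ is divisible by $(1-\tau_\alpha)^2$. Hence
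\[
\|Y\|_q\le2\|(1-A_n)Y\|_q\le C\|(1-\tau_\alpha)^2Y\|_q .
\]

There are two ways to write $\alpha$ as a sum of two roots, and they span different planes. For example,
\[
e_1+e_2=(e_1+e_3)+(e_2-e_3)=(e_1-e_3)+(e_2+e_3).
\]
We use $1-\tau_{\beta+\beta'}=(1-\tau_\beta)+\tau_\beta(1-\tau_{\beta'})$ once for each of them. It then suffices to bound $X'(g)$ for observables $X'=(1-\tau_\beta)(1-\tau_\gamma)X''$, where $\alpha,\beta,\gamma$ are linearly independent roots.

By \eqref{eq:grad}, $X'$ is a sum of two observables that are odd about $\beta$-mirrors. Applying \eqref{eq:slice} to them in the direction $\beta$, we may assume that $g$ is supported on a line perpendicular to $\alpha$ and $\beta$. Each of the two observables is a sum of terms $(1-\tau_{\gamma'})X'''$, where $\gamma'$ is $\gamma$ or its reflection in $\beta^\perp$. In both cases $\alpha,\beta,\gamma'$ are independent. One more use of \eqref{eq:grad} and \eqref{eq:slice}, in the direction $\gamma'$, reduces to $g$ supported at one point, where the bound is trivial.
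\end{proof}

This proves Theorem~\ref{thm:existence}$(iii)$. It also defines $B(f)$ for all $f\in\ell^2(V)$, and we apply Lemma~\ref{lem:chain} to such sums by approximation.

\subsection{Mixing property of $\mu$}

\begin{corollary}\label{cor:green}
For observables $X,X'$ we have $\mathbf{Cov}[X,\tau_xX']\to0$ as $|x|\to\infty$, and
\begin{equation}\label{eq:green}
\mathbf{Var}[X(g)]\le C_X\sum_{x,x'}\frac{|g(x)g(x')|}{1+|x-x'|}.
\end{equation}
\end{corollary}

\begin{proof}
For $\eps>0$ the process $(\tau_xX-\E X)_{x\in\Gamma}$ has a continuous spectral density. By \eqref{eq:grad} and Proposition~\ref{prop:moments}, this density is at most $C/\sum_\alpha|1-e^{2i\alpha\cdot k}|^2$. The bound is integrable and uniform in $\eps$, so it also dominates the spectral measure under any limit point. The first claim now follows from the Riemann--Lebesgue lemma. The second follows because the Fourier transform of the bound is a multiple of the Green function of simple random walk on $\Gamma$.
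\end{proof}

By \eqref{eq:cut} the measure $\mu$ has no defects, and the Gibbs property passes to the limit. This completes the proof of Theorem~\ref{thm:existence}.

\section{The pinch point}
In this section and the next we work under $\mu$. Let $\CC$ be the convex cone of functions
\begin{equation}\label{eq:cone}
b(s)=\int_{[0,\infty)}\frac{s^2}{s^2+E^2}\,\varpi(dE),\qquad s\ne0,
\end{equation}
where $\varpi$ is a finite positive measure. They are nondecreasing in $|s|$ and satisfy $|sb'(s)|\le b(\infty)$. The sets $\{b\in\CC:b(\infty)\le C\}$ are compact under pointwise convergence.

\begin{lemma}\label{lem:spectral}
There is a bounded version of $S$ with the following properties.
\begin{itemize}
\item[$(a)$] For $|k|<1$, the vector $\tan(k/2)=(\tan(k_j/2))_{j\le3}$ is a null vector of $S_k$.
\item[$(b)$] For every root $\alpha$, and all $p\in\R^3$ and $z\in\mathbb C^3$ orthogonal to $\alpha$, there is $b\in\CC$ such that $b(\infty)\le C|z|^2$ and $|S_{p+s\ha}[z]-b(s)|\le C|s||z|^2$ for $0<|s|\le1$.
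\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi_\eta$ be an $L^2$-normalized Gaussian of width $1/\eta$, and evaluate \eqref{eq:S} at $f=ze^{ik\cdot x}\chi_\eta(x)$. We define $S_k[z]$ to be the limit as $\eta\to0$ along a fixed ultrafilter. By Lebesgue's differentiation theorem this is a version of $S$.

If $\hat\psi$ is smooth and supported in the unit ball, and $\hat f=2i\hat\psi\tan(k/2)$, then $\frac12(f_j(x)+f_j(x+e_j))=\psi(x+e_j)-\psi(x)$. The ice rule then gives $B(f)=0$. This proves $(a)$ for almost every $k$, and hence for our version at every $k$.

For $(b)$ let $|z|=1$, and write $x=y+t\ha$ with $y\perp\alpha$. The function $f(\cdot+U)$ has the product form $\chi(t)u(y)z$. Let
\[
X=\sum_v\omega(\alpha\cdot v)\,u(y(v))\,z\cdot B(v),
\]
where $\omega(j)$ is $1$ for $|j|\le1$, $\frac12$ for $|j|=2$, and $0$ otherwise. Then $X$ is odd about $\alpha^\perp$. With $\ell=|2\alpha|$, Theorem~\ref{thm:existence}$(iii)$ gives $\|X\|_2\le C$ and
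\begin{equation}\label{eq:packet}
\Big\|B(f(\cdot+U))-\sum_n\chi(n\ell)\tau_\alpha^nX\Big\|_2\le C(|s|+\eta).
\end{equation}

By reflection symmetry, $c_n=\E[\bar X\tau_\alpha^nX]$ is real and even in $n$. Lemma~\ref{lem:chain}$(a)$ applied to $\tau_\alpha X$ gives $c_n=-\int\lambda^{n-2}d\rho$ for $n\ge2$. Since $(c_n)$ is positive definite, it follows that $\sum_nc_n\ge0$ and that $\tilde\rho=2\rho/(1-\lambda)$ has mass at most $3c_0$. The spectral density of $(\tau_\alpha^nX)_n$ is
\[
\sum_nc_n\cos n\vartheta=\sum_nc_n+O(\vartheta^2)+\int\sum_{j\ge0}(1-\lambda)\lambda^j\big(1-\cos(j+2)\vartheta\big)\,\tilde\rho(d\lambda).
\]
The inner sum is an average over a geometric variable $j$, which is the integer part of an exponential variable of rate $E=-\log\lambda$. Replacing $j+2$ by this variable gives $\vartheta^2/(\vartheta^2+E^2)$, with an error of at most $2|\vartheta|$. So the spectral density is within $C|\vartheta|$ of a uniformly bounded element of $\CC$. The second moment of the sum in \eqref{eq:packet} is the integral of this density against a measure that tends to $\ell^{-1}\delta_{\ell s}$. We conclude by averaging over $U$ and letting $\eta\to0$.
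\end{proof}

\begin{proof}[Proof of part $(i)$ of Theorem~\ref{thm:main}]
For every $k\ne0$ the roots not orthogonal to $k$ span $\R^3$. By compactness, there are three independent roots with $|\alpha\cdot k|\ge|k|/C$. For such a root and small $k$, we can make any $z$ orthogonal to $\alpha$ by subtracting a multiple of $\tan(k/2)$. The result has norm $O(|z|)$, and its derivative in $k$ is $O(|z|/|k|)$. Using Lemma~\ref{lem:spectral} along the three roots in turn, we get for small $k,k'$
\begin{equation}\label{eq:equi}
\|S_k-S_{k'}\|\le C\big(|k-k'|/|k|+|k|\big).
\end{equation}
The same lemma with $p=0$ shows that $\kappa_\alpha[z]=\lim_{s\to0}S_{s\ha}[z]$ exists for $z\perp\alpha$.

By \eqref{eq:equi}, every sequence $\delta\to0$ has a subsequence along which $S_{\delta k}$ converges locally uniformly on $\R^3\setminus\{0\}$. The limit $\Sigma_k$ is continuous and has $k$ as a null vector. For $p,z\perp\alpha$, the function $s\mapsto\Sigma_{p+s\ha}[z]$ belongs to $\CC$. It equals $\kappa_\alpha[z]$ when $p=0$, and by \eqref{eq:equi} it tends to $\kappa_\alpha[z]$ as $s\to\infty$ for every $p$. It suffices to show that all $\kappa_\alpha$ equal one scalar $\kappa$ and that $\Sigma=\kappa\Pi$.

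We will use the following observation.
\begin{itemize}
\item[$(*)$] If $\Sigma_{p+s\ha}[z]=\kappa_\alpha[z]$ for one $s\ne0$, then $\Sigma_{p+s\ha}(z,z')=\kappa_\alpha(z,z')$ for all $s\neq 0$ and $z'\perp\alpha$, and $\kappa_\alpha(z,p)=0$.
\end{itemize}
Indeed, an element of $\CC$ that attains its supremum is constant. So $z$ is a null vector of the nonnegative form $\kappa_\alpha-\Sigma_{p+s\ha}$ on $\alpha^\perp$. The last claim follows by letting $s\to0$.

\textbf{Step I:} \emph{four special planes.} Let $n$ be a unit vector parallel to $(1,\pm1,\pm1)$. The plane $n^\perp$ contains three lines spanned by roots, at angles of $60^\circ$. Let $\alpha,\beta$ span two of them. A line $p+\R\ha$ in this plane, with $0\neq p\perp\alpha$, meets $\R\beta$ at some $s\neq0$. Hence $\kappa_\beta[n]\le\kappa_\alpha[n]$, and equality holds by symmetry. By $(*)$, $n$ is an eigenvector of $\kappa_\alpha$. Each root lies in two of the four planes, and their normals are neither parallel nor orthogonal. So each $\kappa_\alpha$ is a scalar, and these scalars have a common value $\kappa$. By $(*)$ again, $n$ is an eigenvector of $\Sigma_k$ with eigenvalue $\kappa$ for all $k\in n^\perp$.

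On any line $k=p+s\ha$ with $p\ne0$, put $u=s^2/|k|^2$. Since $\Pi_k[p]=|p|^2u$, formula \eqref{eq:cone} gives
\begin{equation}\label{eq:convex}
R:=\frac{\Sigma_k[p]}{\Pi_k[p]}=\int\frac{\varpi(dE)}{u+(1-u)E^2/|p|^2},
\end{equation}
where $\varpi$ has mass $\kappa$. Thus $R$ is a convex function of $u\in(0,1]$ with $R(1)=\kappa$, and it is either constant or strictly convex.

For $k\in n^\perp$, the number $R$ is the remaining eigenvalue of $\Sigma_k$ on $k^\perp$, whichever root $\alpha\in n^\perp$ is used. At $u=1/4$ the line meets $\R\beta$, so $R(1/4)=\kappa$. Therefore $R\le\kappa$ for $u\ge1/4$, and $R\ge\kappa$ for $u\le1/4$. Every $k\in n^\perp$ is in the first case for one of the three roots and in the second case for another. So $R=\kappa$, and $\Sigma=\kappa\Pi$ on the four planes.

\textbf{Step II:} \emph{a generic line.} For generic $p\perp\alpha$, the line $p+\R\ha$ meets the two special planes not containing $\alpha$ at two distinct values of $u\in(0,1)$. So $R$ equals $\kappa$ at three points, and is therefore constant. Also $(*)$ applies to the vector $z$ orthogonal to $\alpha$ and $p$. As $k,p,z$ form a basis for $s\ne0$, we get $\Sigma=\kappa\Pi$ on the line, and everywhere by continuity.
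\end{proof}

\section{Gaussian fluctuations}
Fix a root $\alpha$ and write $x=y+t\ha$ and $\ell=|2\alpha|$ as before. A \emph{profile} is a Schwartz function $u:\alpha^\perp\to\alpha^\perp$.

\subsection{Second moments}
Let $f,f'$ be real, bounded, rapidly decaying, and continuous off finitely many planes. Then
\begin{equation}\label{eq:cov}
\E[B_L(f)B_L(f')]\to\kappa\langle f,\Pi f'\rangle .
\end{equation}
Indeed, by Theorem~\ref{thm:existence}$(iii)$ we may assume that $f=f'$ and that $\hat f$ is smooth with compact support. For large $L$, the second moment of $B(f((\cdot+U)/L))$ given $U$ is then a $\Gamma$-periodic function of $U$ with spectrum in a small ball, and so is constant. Now \eqref{eq:cov} follows from \eqref{eq:S} and Theorem~\ref{thm:main}$(i)$.

The same argument shows that, for every profile $u$,
\begin{equation}\label{eq:slab}
\lim_{m\to\infty}\limsup_{L\to\infty}\Big|\frac{\|B(\one_{0<t<m\ell}\,u(y/L))\|_2^2}{m\ell L^2}-\kappa\|u\|_2^2\Big|=0 .
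\end{equation}
Here we approximate $\one_{(0,1)}$ and $u$ by functions with compact spectrum. The frequencies then satisfy $|k|\le C/m$. As $L\to\infty$ their directions concentrate on $\pm\ha$, where $\Pi$ is the identity on $\alpha^\perp$.

\subsection{Fourth moments}
There are four roots $\beta$ with $\alpha\cdot\beta=1$, and any three of them are independent. Let $\zeta_0$ be the sum of $B(v)$ over a set of representatives of $V/\Gamma$, and put
\[
\zeta=\prod_{\beta:\,\alpha\cdot\beta=1}(1-\tau_\beta^2)^2\,\zeta_0,\qquad Z(g)=L^{-3/2}\sum_{x\in\Gamma}g(x)\cdot\tau_x\zeta .
\]

\begin{lemma}\label{lem:four}
Fix $A<\infty$. As $L\to\infty$, we have $\E Z(g)^4-3(\E Z(g)^2)^2\to0$, uniformly over $g:\Gamma\to\R^3$ with $|g|\le A$ and support in $\{|x|\le AL\}$.
\end{lemma}

\begin{proof}
Let $\beta$ be one of the four roots. We have $Z(g\one_{\beta\cdot x=i})=(1-\tau_\beta)^2Y_i$, where $Y_i$ is supported within bounded distance of the plane $\{\beta\cdot x=i\}$, and $\|Y_i\|_2\le CL^{-1/2}$ by Proposition~\ref{prop:moments}. We sum over $i$, using Lemma~\ref{lem:chain}$(a)$ and $\max_{[0,1]}\lambda^n(1-\lambda)^2=O(n^{-2})$. This gives
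\begin{equation}\label{eq:orth}
|\E[F\,Z(g\one_{\beta\cdot x\ge j})]|\le CL^{-1/2}\|F\|_2
\end{equation}
for every $F$ supported in $\{\beta\cdot x\le j+O(1)\}$. The same holds with $-\beta$ in place of $\beta$.

Fix a large $w$, and cut $Z=Z(g)$ into $O(L/w)$ layers $Z_n=Z(g\one_{\lfloor\beta\cdot x/w\rfloor=n})$. By Proposition~\ref{prop:moments}, $\|Z_n\|_6\le C\sqrt{w/L}$, and partial sums such as $Z_{<n}$ are bounded in $L^6$. Expanding $Z_{\le n}^4-Z_{<n}^4$ and summing over $n$, we find
\begin{align*}
\E Z^4={}&4\sum_m\E[(Z_{\le m}^3-Z_{<m}^3)Z_{>m}]+12\sum_{m<n}\E[Z_{<m}Z_mZ_n^2]\\
&+6\sum_{m<n}\E[Z_m^2Z_n^2]+o(1).
\end{align*}
The first two sums are $O(w^{-1/2})$, by \eqref{eq:orth} applied to $Z_{>m}$ and to $Z_{<m}$ respectively. Similarly $\E Z^2=\sum\E Z_n^2+O(w^{-1/2})$. Hence both moments change by $O(w^{-1/2})+o(1)$ when $g$ is multiplied by an arbitrary sign on each layer.

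We do this for the four roots in turn, with independent uniform signs, and average over the signs. A \emph{cell} is an intersection of four layers, one for each root. Let $Z_D$ be the contribution of the cell $D$, so that $|Z_D|\le C_wL^{-3/2}$. The averaged second moment is $\sum_D\E Z_D^2$. The averaged fourth moment is the sum of $\E[Z_{D_1}\cdots Z_{D_4}]$ over those quadruples such that, for each root, some pairing of $\{1,2,3,4\}$ joins only cells in equal layers.

We claim that only $O_w(L^5)$ quadruples arise when the four roots do not all use the same pairing. Choose $x_i\in D_i$. To the pairing $\{1,2\},\{3,4\}$ associate the vector $x_1+x_2-x_3-x_4$, and likewise for the other two pairings. The vector of a pairing has a bounded scalar product with every root that uses a different pairing. If a pairing is used by $j$ roots, its vector therefore takes $O_w(L^{\max(j-1,0)})$ values. The three vectors and $\sum x_i$ determine the quadruple, and the claim follows.

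The remaining quadruples consist of two pairs of equal cells. So the averaged fourth moment is $3\E(\sum_DZ_D^2)^2+o(1)$. The variance of $\sum_DZ_D^2$ tends to $0$ by mixing. We let $L\to\infty$ and then $w\to\infty$.
\end{proof}

\subsection{The martingale}

\begin{lemma}\label{lem:qv}
Let $u$ be a profile and $I=[t_0,t_0+\delta)$. As $\delta\to0$, uniformly in $t_0$,
\[
\limsup_{L\to\infty}\,\sup_W\big|\E\big[W\big(B_L(\one_I(t)u(y))^2-\kappa\delta\|u\|_2^2\big)\big]\big|=o(\delta),
\]
where $W$ ranges over observables with $|W|\le1$ that are supported in $\{t\le Lt_0+1\}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:existence}$(iii)$ we may assume that $u$ has compact support. Fill the slab $\{t\in LI\}$, up to a margin of bounded width, with $N\sim\delta L/(m\ell)$ consecutive blocks of size $m$. Let $X_n$ be the contribution to $B_L(\one_Iu)$ of the vertices in the interior of block $n$. We let $L\to\infty$ and then $m\to\infty$. In this limit $B_L(\one_Iu)-\sum X_n\to0$ in $L^2$. By \eqref{eq:slab} and \eqref{eq:cov},
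\[
N\|X_1\|_2^2\to\kappa\delta\|u\|_2^2,\qquad\Big\|\sum X_n\Big\|_2^2\to\kappa\|\Pi(\one_Iu)\|_2^2=\kappa\delta\|u\|_2^2-o(\delta).
\]
The last equality holds because the directions of the frequencies of $\one_Iu$ concentrate on $\pm\ha$ as $\delta\to0$. By Lemma~\ref{lem:chain}$(c)$, it remains to show that $\sum(X_n^2-\E X_n^2)\to0$ in $L^1$.

Translate the first block so that it starts at $t=0$. Let $\chi$ be its indicator, viewed as a function of $\alpha\cdot x\in2\Z$, and let $\mathsf s$ be the shift by $4$. The operator $(1-\mathsf s)^8$ has dense range in $\ell^2(2\Z)$. So there is a finitely supported $\chi'$, depending only on $m$, with $\|\chi-(1-\mathsf s)^8\chi'\|_{\ell^2}\le1$. Let
\[
X_1'=Z\big(\chi'(\alpha\cdot x)u(y/L)\big),\qquad X'_{n+1}=\tau_\alpha^mX_n' .
\]
Each $\tau_\beta^2$ in the definition of $\zeta$ shifts $\alpha\cdot x$ by $4$ and changes $u(y/L)$ by $O(1/L)$. Summation by parts and Theorem~\ref{thm:existence}$(iii)$ therefore give $\limsup_LL\|X_1-X_1'\|_2^2\le C$, with $C$ independent of $m$. Since $\|X_1\|_2^2\le Cm/L$, we get $\limsup_L\E|\sum X_n^2-\sum X_n'^2|\le C\delta/\sqrt m$.

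For any choice of signs, Lemma~\ref{lem:four} applies to $Z=\sum\pm X_n'$. We average its conclusion over independent uniform signs. The average of $\E Z^4$ is $3\E(\sum X_n'^2)^2+O(1/L)$. By Proposition~\ref{prop:moments}, the covariance matrix of $(X_n')$ has operator norm $O(1/L)$, so the average of $(\E Z^2)^2$ is $(\sum\E X_n'^2)^2+O(1/L)$. Thus $\mathbf{Var}[\sum X_n'^2]\to0$ for fixed $m$.
\end{proof}

\begin{proof}[Proof of part $(ii)$ of Theorem~\ref{thm:main}]
Let $u$ be a profile such that $\hat u$ has compact support not containing $0$. Define a real function $u^*$ by $\widehat{u^*}(p)=-ip\cdot\hat u(p)/|p|$, and put
\[
f_{I,u}=\one_I(t)\big(u(y)+u^*(y)\ha\big).
\]
For $k=p+s\ha$ with $p\ne0$, the map $z\mapsto\Pi_k(z-i\ha\,p\cdot z/|p|)$ is an isometry from $\alpha^\perp$ onto $k^\perp$, because $|s+i|p||=|k|$. So a finite sum $f=\sum_jf_{I_j,u_j}$ over disjoint intervals has $\|\Pi f\|_2^2=\sum|I_j|\|u_j\|_2^2$, and such $\Pi f$ are dense in the range of $\Pi$. By \eqref{eq:cov} it suffices to find the limit of $\E e^{iB_L(f)}$ for these $f$.

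Let $I=[t_0,t_0+\delta)$ and $M=B_L(f_{I,u})$, and let $W$ be as in Lemma~\ref{lem:qv}. We claim that
\begin{equation}\label{eq:lindeberg}
\E[WM]\to0,\quad\limsup_L\big|\E[W(M^2-\kappa\delta\|u\|_2^2)]\big|=o(\delta),\quad\limsup_L\E|M|^3=O(\delta^{3/2}).
\end{equation}
The third claim follows from Theorem~\ref{thm:existence}$(iii)$. The second follows from Lemma~\ref{lem:qv} and \eqref{eq:cov}, since $\|\Pi(\one_Iu^*\ha)\|_2^2=o(\delta)$.

For the first claim, let $f'$ be supported in $\{t\le t_0\}$. Then
\[
\langle f_{I,u},\Pi f'\rangle=-\langle\operatorname{div}f_{I,u},(-\nabla^2)^{-1}\operatorname{div}f'\rangle .
\]
After a Fourier transform in $y$, the operator $(-\nabla^2)^{-1}$ has kernel $e^{-|p|(t-t')}/(2|p|)$ for $t\ge t'$. The integral of $\operatorname{div}f_{I,u}$ against $e^{-|p|t}$ is $\int_Ie^{-|p|t}(|p|\widehat{u^*}+ip\cdot\hat u)\,dt=0$. So the scalar product vanishes. Now delete a bounded number of layers of vertices from $M$, which changes it by $o(1)$ in $L^2$, so that a mirror separates it from $W$. By \eqref{eq:cov}, $\E[\theta M\,M]\to0$, and the claim follows from Lemma~\ref{lem:chain}$(a)$.

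Subdivide the intervals of $f$ so that their lengths are at most $\delta$, and order them from left to right. Let $W_j=\exp(i\sum_{l<j}B_L(f_{I_l,u_l}))$. By \eqref{eq:lindeberg} and Taylor's formula, in the limit $L\to\infty$,
\[
\E W_{j+1}=\big(1-\tfrac\kappa2|I_j|\|u_j\|_2^2\big)\E W_j+o(|I_j|).
\]
Letting $\delta\to0$ gives $\E e^{iB_L(f)}\to\exp(-\frac\kappa2\|\Pi f\|_2^2)$. By linearity this identifies all finite-dimensional limits. Theorem~\ref{thm:existence}$(iii)$ gives the convergence of moments. It also bounds the second moments of the local Fourier coefficients of $B_L$ uniformly, which gives tightness in $H^{-s}_{\mathrm{loc}}$ for $s>3/2$.
\end{proof}

\section{Positivity of $\kappa$}
For a root $\alpha$, let $\T_n$ be the torus with periods $2n\alpha\Z\oplus n(\Gamma\cap\alpha^\perp)$. The $\alpha$-mirrors cut it into $2n$ slabs, and two opposite mirrors cut it into halves $\T^\pm$.

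Let $F$ be an observable in $\T^+$. We define a vector $\Psi_F$ indexed by the values of $\sigma$ on the legs of $\T^+$ at mirror vertices. Its entries are obtained by summing, over the other legs of $\T^+$, the product of $F$ with the weights of all edges and non-mirror vertices of $\T^+$. We divide by the square root of the partition function. With $\mathbf K$ the tensor product of the matrices \eqref{eq:K} over the mirror vertices,
\[
\E[\theta F\,F']=\langle\Psi_F,\mathbf K\Psi_{F'}\rangle,\qquad\mathbf K\ge0 .
\]

\subsection{An infrared bound for the colours}
For a real function $h$ on the edges, let $h_a$ be its value on the edge of the leg $a$, and let $\bar h_v$ be its mean over the four edges at $v$. Put
\[
Y(h)=\sum_v\sum_{a\text{ at }v}(h_a-\bar h_v)\sigma_a,\qquad D(h)=\sum_v\sum_{a\text{ at }v}(h_a-\bar h_v)^2 .
\]
Let $\pi_0$ be the probability that the four colours at a vertex agree. Let $\pi_1$ be the probability that they agree on each side of a given mirror through the vertex, but differ between the two sides. Finally let $r=c/(2+c)$.

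\begin{proposition}\label{prop:IR}
Under $\nu_\eps$, every finitely supported $h$ satisfies
\[
\E Y(h)^2\le\lambda_0 D(h),\qquad\text{where}\quad\lambda_0=4\,\frac{\pi_1+r^2\pi_0}{1-r^2}.
\]
\end{proposition}

\begin{proof}
Fix $\lambda>\lambda_0$. Let $Q(h)=\E Y(h)^2-\lambda D(h)$, and let $Q_n$ be the same form on $\T_n$. We first show that, for large $n$, the associated bilinear form satisfies $Q_n(\theta h,h)\ge0$ for all $h$ supported in $\T^+$.

At a mirror vertex $v$, let $b_v$ be the sum of $h$ over the two legs in $\T^+$, and let $\sigma_v^\pm$ be the sum of the two colours in $\T^\pm$. Then $D(\theta h,h)=-\frac14\sum b_v^2$, and
\[
Y(h)=F+\sum_vb_vG_v,\qquad G_v=(\sigma_v^+-\sigma_v^-)/4,
\]
where $F$ is supported in $\T^+$. Let $K_1$ be the first block of $K$. Inserting $G_v$ in an expectation replaces $K$ at $v$ by $J\oplus0$, where $J=\frac c2\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Inserting $\theta G_v$ replaces it by $J^T\oplus0$. Define
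\[
\Phi=\Psi_F+\sum_vb_v(K_1^{-1}J\oplus0)_v\Psi_1 .
\]
The expansions of $\langle\Phi,\mathbf K\Phi\rangle\ge0$ and of $\E[Y(\theta h)Y(h)]$ agree, except for the terms where the same vertex $v$ appears twice. In the second expansion such a term is $-b_v^2\pi_1$. In the first it is $b_v^2(\pi_0+\pi_1)r^2/(1-r^2)$, because $J^TK_1^{-1}J=r^2K_1/(1-r^2)$. These probabilities are computed on $\T_n$. Hence $\E[Y(\theta h)Y(h)]\ge-\frac14(\lambda_0+o(1))\sum b_v^2$, as required.

It follows that $Q_n(h)\le\frac12(Q_n(h^+)+Q_n(h^-))$ for every $h$, where $h^\pm$ is the symmetric function equal to $h$ on $\T^\pm$. This gives the chessboard estimate~\cite{FILS}
\begin{equation}\label{eq:chess}
Q_n(h)\le\frac1{2n}\sum_jQ_n(h^{(j)}),
\end{equation}
where $h^{(j)}$ equals $h$ on slab $j$ and is symmetric in all $\alpha$-mirrors. To see this, maximize the difference of the two sides over the functions that equal some $h^{(j)}$ on each slab. Reflections of a maximizer are maximizers, and repeated reflection produces one of the $h^{(j)}$, for which the difference is zero.

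We now combine the six directions. Let $\|\nabla h\|^2$ be the sum of $(h_e-h_{e'})^2$ over all pairs of perpendicular edges with a common vertex. Let $\|\nabla_\alpha h\|^2$ be the part that comes from pairs separated by an $\alpha$-mirror. Let $\Lambda\ge0$ be the smallest constant such that $Q(h)\le\Lambda\|\nabla h\|^2$ for all finitely supported $h$. It is finite by Proposition~\ref{prop:LY}.

Fix such an $h$ and let $n\to\infty$ in \eqref{eq:chess}. By Proposition~\ref{prop:LY} again, $Q_n(h^{(j)})/(2n)$ has the same limit as $Q(h^{(j,n)})/(2n)$, where $h^{(j,n)}$ is the function $h^{(j)}$ on $\LL$ truncated to $2n$ slabs. Since $h^{(j)}$ has no gradient across $\alpha$-mirrors, we obtain
\[
Q(h)\le\Lambda\big(\|\nabla h\|^2-\|\nabla_\alpha h\|^2\big).
\]
Averaging over the six families of mirrors gives $\Lambda\le\frac56\Lambda$. So $\Lambda=0$.
\end{proof}

\subsection{Open strands}
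Let $P$ be the transition operator of simple random walk on $\LL$, and let $G=\sum_{j\ge0}P^j(v,v)$. We first check that
\begin{equation}\label{eq:G}
G<1.8 .
\end{equation}
Say that a vertex has type $i$ if its legs are perpendicular to $e_i$. Types $i$ and $j$ are joined along the third direction $e_l$, so in Fourier variables $P$ is the $3\times3$ matrix with zero diagonal and $P_{ij}=\frac12\cos k_l$. Put $\varsigma=\sum\sin^2k_j$. We invert $1-P$, and average over the three types and over $k_1\mapsto k_1+\pi$. With $\langle\cdot\rangle$ the average over $[-\pi,\pi]^3$, this gives
\[
G=\Big\langle\frac{(3+\varsigma/3)(1+\varsigma)}{(1+\varsigma)^2-\prod\cos^2k_j}\Big\rangle\le\Big\langle\frac1\varsigma+\frac8{9+\varsigma}\Big\rangle .
\]
The inequality uses $\prod\cos^2k_j\le(1-\varsigma/3)^3$, by which the denominator is at least $\varsigma(9+\varsigma)^2/27$. Now $\langle1/\varsigma\rangle$ is $\frac23$ times the Green function of $\Z^3$ at the origin, which is $1.516\ldots$~\cite{Wat}. Since $\varsigma\in[0,3]$ has mean $3/2$, convexity gives $\langle8/(9+\varsigma)\rangle\le7/9$. This proves \eqref{eq:G}.

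\begin{proposition}\label{prop:open}
Let $c\in[1,6/5]$. There is $m_0>0$ such that, for every small $\eps$ and all sufficiently large tori, each leg lies on an open strand with probability at least $m_0$.
\end{proposition}

\begin{proof}
Consider a limit point of $\nu_\eps$ as $\eps\to0$. It satisfies Proposition~\ref{prop:IR}, and by \eqref{eq:cut} the two colours on each edge agree. Let $\sigma_v$ be the sum of the four colours at $v$. For $h_{vv'}=g(v)+g(v')$ we then have
\[
Y(h)=\sum_v(1-P)g(v)\,\sigma_v,\qquad D(h)=4\langle(1-P)g,(1+P)g\rangle .
\]
Take $g=\sum_{j<N}P^j\one_v$ and let $N\to\infty$. Then $D(h)\to4(2G-1)$, and $Y(h)\to\sigma_v$ in $L^2$ by \eqref{eq:green}. Since $\E\sigma_v^2=16\pi_0$, we get $(1-r^2)\pi_0\le(2G-1)(\pi_1+r^2\pi_0)$. For $c\le6/5$ we have $r\le3/8$, and \eqref{eq:G} gives
\begin{equation}\label{eq:ratio}
\pi_1\ge\Big(\frac{1-r^2}{2.6}-r^2\Big)\pi_0\ge\Big(\frac r2+\frac1{500}\Big)\pi_0 .
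\end{equation}

Now take a torus and a vertex $v$. We sum the loop weights away from $v$, without the factors $2$ of the components that reach $v$. Let $A_*$ be the total weight of the configurations in which all four legs of $v$ lead to cuts. In any other configuration two of the legs are joined to each other, and this singles out one of the three pairings. Let $A_1,A_2,A_3$ be the corresponding weights, with $A_3$ for opposite legs, and let $A=A_1+A_2+A_3+A_*$.

The colourings that are constant at $v$ have total weight $(2+c)A$. Those of the three other types have weights
\[
c(A_1+A_*),\qquad c(A_2+A_*),\qquad(2-c)(A_3+A_*).
\]
So the partition function is at most $2(2+c)A$, and $\pi_0\ge\frac12$. The mean of $\pi_1$ over the two mirrors through $v$ is at most $\frac r2(1+A_*/A)\pi_0$. As \eqref{eq:ratio} holds for every limit point, $A_*/A$ is bounded below for small $\eps$ and large tori. Finally, the event that all four legs lead to cuts has weight $2(2+c)A_*$, and hence probability at least $A_*/A$.
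\end{proof}

\subsection{Flux through a mirror}
Let $\alpha=e_1+e_2$ and $H=\alpha^\perp$. For a real, compactly supported $\psi$, let $N(\psi)=\sum_{v\in H}\psi(v)\,\alpha\cdot B(v)$.

\begin{lemma}\label{lem:uncertainty}
For $c\in[1,6/5]$,
\[
\Big(\sum_{v\in H}\psi(v)^2\Big)^2\le C\,\E_\mu[N(\psi)^2]\sum_{v,v'\in H}\frac{|\psi(v)\psi(v')|}{1+|v-v'|}.
\]
\end{lemma}

\begin{proof}
Consider the arrow model on $\T_n$, and the unit vector $\Omega=\mathbf K^{1/2}\Psi_1$. At a vertex of $H$, let $|0\rangle=(|{+-}\rangle+|{-+}\rangle)/\sqrt2$, and define
\[
\mathsf n=\operatorname{diag}(1,-1,0,0),\qquad\mathsf u=|{++}\rangle\langle0|+|0\rangle\langle{--}| .
\]
Note that $\alpha\cdot B(v)=2\mathsf n_v$ and that $\mathsf n$ commutes with $K$. Put $\mathsf N=\sum\psi(v)\mathsf n_v$ and $\mathsf A=\sum\psi(v)(\mathsf u-\mathsf u^T)_v$. Since $[\mathsf n,\mathsf u-\mathsf u^T]=\mathsf u+\mathsf u^T$,
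\begin{equation}\label{eq:comm}
\sum_v\psi(v)^2\langle\Omega,(\mathsf u+\mathsf u^T)_v\Omega\rangle=2\langle\mathsf N\Omega,\mathsf A\Omega\rangle\le\|N(\psi)\|_2\,\|\mathsf A\Omega\| .
\end{equation}

We express both sides through loops. Taking the expectation of $\mathsf u_v$ in $\Omega$ replaces the weight $K$ at $v$ by $K^{1/2}\mathsf uK^{1/2}=\sqrt{1+c}\,\mathsf u$. This is $\sqrt{(1+c)/2}$ times the indicator that exactly three arrows point towards $v$. Reversing one of these three arrows gives three configurations that obey the ice rule, with total weight $2+c$. So $\mathsf u_v$ is $\gamma_c=\sqrt{(1+c)/2}\,/(2+c)$ times a sum over the four legs of $v$, in which a \emph{sink} is inserted on the leg. By this we mean that the component through the leg must be oriented towards the insertion from both sides. In the same way $\mathsf u_v^T$ inserts a \emph{source}.

With a single insertion, an open strand has one orientation instead of two, and a closed loop has none. Hence $\langle\Omega,(\mathsf u+\mathsf u^T)_v\Omega\rangle\ge4\gamma_cm_0$ by Proposition~\ref{prop:open}.

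Next, insert the difference of a sink and a source on each of two legs. If the legs lie on different components, the result is $0$. If they lie on the same component, only the two terms with one sink and one source survive, and each has one orientation. So the expectation is minus the probability that the legs are connected, which is minus the correlation of their colours. As $\mathsf A$ is antisymmetric,
\[
\|\mathsf A\Omega\|^2\le C\sum_v\psi(v)^2+\gamma_c^2\,\E_{\nu_{\T_n,\eps}}\Big[\Big(\sum_v\psi(v)\sigma_v\Big)^2\Big].
\]
We insert both bounds in \eqref{eq:comm} and let $n\to\infty$. We then apply \eqref{eq:green} to $\nu_\eps$ and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of part $(iii)$ of Theorem~\ref{thm:main}]
Fix a smooth compactly supported $\phi$ with $\phi(0)=1$, and $M\ge2$. Let
\[
\psi_M(x)=\phi(x_1/M)\phi(x_2/M)\phi(x_3),\qquad\psi=\psi_M(\cdot/L).
\]
The first sum in Lemma~\ref{lem:uncertainty} is of order $ML^2$, and the second is $O(ML^3\log M)$. So
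\begin{equation}\label{eq:lower}
\E N(\psi)^2\ge\frac{ML}{C\log M}.
\end{equation}

By the ice rule, $-N(\psi)$ is the sum, over the edges to the right of $H$, of the increment of $\psi$ along the arrow. The trapezoid rule has error $O(L^{-3})$ on each edge, so
\[
-N(\psi)=L^{1/2}B_L(\one_{\alpha\cdot x>0}\nabla\psi_M)+\frac12\sum_{v\in H}\ \sum_{a\text{ right leg at }v}\sigma_a\,e_a\cdot\nabla\psi(v)+O_M(1).
\]
The right legs at a vertex of $H$ have directions $e_1$ and $e_2$. The coefficients in the double sum are therefore $O(1/(ML))$. This sum has mean zero, and by \eqref{eq:green} its variance is at most $CL\log M/M$. We divide by $L^{1/2}$, and use \eqref{eq:cov} and \eqref{eq:lower} as $L\to\infty$, to get
\[
\sqrt\kappa\,\|\nabla\psi_M\|_2\ge\Big(\frac M{C\log M}\Big)^{1/2}-\Big(\frac{C\log M}M\Big)^{1/2}.
\]
The right-hand side is positive for large $M$, and hence $\kappa>0$.
\end{proof}

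\end{document}
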